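\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\z}{\mathfrak z}
\newcommand{\m}{\mathfrak m}
\newcommand{\Cat}{\mathcal C}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Tensor Rigidity of Nonsymmetrizable Kac-Moody algebras}
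\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that quantum groups do not extend to nonsymmetrizable Kac-Moody
algebras. For every indecomposable generalized Cartan matrix we determine the
formal deformations of the tensor category of integrable highest weight modules.
If the matrix is not symmetrizable, each deformation is equivalent to a rescaling
of the associativity constraint by a $3$-cocycle on the central characters, and
it is trivial if it comes from a bialgebra. Without any formal parameter, we also
prove that in a balanced braided category with the fusion rules of such an
algebra, the square of the braiding of any two simple objects is a scalar.
\end{abstract}

\subjclass[2020]{17B67, 17B37, 18M15}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The quantum group of Drinfeld and Jimbo \cite{D1,J} deforms the enveloping
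algebra of a Kac-Moody algebra whose Cartan matrix $A=(a_{ij})$ is symmetrizable.
Two of its features account for most of its uses:
\begin{itemize}
\item[(i)] The integrable highest weight modules deform, and their characters
and tensor product multiplicities do not change \cite{Lu}.
\item[(ii)] The tensor category which they form does change. It acquires a new
associativity constraint and a braiding which is not symmetric \cite{D2,EK}.
\end{itemize}

Symmetrizability has gradually disappeared from the hypotheses of the classical
theory. Kumar and Mathieu \cite{Ku,M} proved the Weyl-Kac formula for the maximal
integrable highest weight modules over any Kac-Moody algebra. Very recently Chen,
Su and Yang \cite{CSY} proved, again for any $A$, that the Serre relations are
defining relations and that the irreducible integrable highest weight modules are
unitary. These modules therefore generate a semisimple tensor category $\Cat$.
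This leaves the question whether the quantum theory can also dispense with
symmetrizability.

It is well known that the usual formulas cannot. In a Hopf algebra with
skew-primitive Chevalley generators, the quantum Serre relations call for
parameters with $q_i^{a_{ij}}=q_j^{a_{ji}}$ (see \cite{R,AS}). That observation
concerns one form of the coproduct. It does not exclude a coproduct involving
infinite sums over imaginary roots, a quasi-Hopf algebra, or a tensor category
with no algebra behind it.

In this paper we answer the question in the negative, with no assumption on the
form of the deformation. Let $A$ be indecomposable and not symmetrizable. We prove
that, up to equivalence, the formal deformations of $\Cat$ are obtained by
multiplying the associativity constraint by scalars which depend only on central
characters (Theorem~\ref{thm:main}). None of the nontrivial ones comes from a
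bialgebra, and there are no nontrivial ones at all when $A$ has corank at most
$2$. For symmetrizable $A$ the same computation shows that Drinfeld's deformation
is the only further one. So, apart from these scalars, $\Cat$ can be deformed if
and only if $A$ is symmetrizable.

A formal statement leaves room for isolated examples, and the equations
$q_i^{a_{ij}}=q_j^{a_{ji}}$ can indeed have nontrivial solutions in roots of
unity. Our second result deals with this. In any balanced braided category with
the fusion rules of $\Cat$, the square of the braiding of two simple objects is a
scalar (Theorem~\ref{thm:balanced}). The braid group representations on the
tensor powers of a simple object are then rescaled representations of the
symmetric groups.

Deformations of a tensor category are governed by the cohomology of Davydov and
Yetter \cite{Da,Y}. For a finite-dimensional semisimple Lie algebra the relevant
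computation is due to Drinfeld \cite{D2}; see \cite{Ch} for a recent derived
version. For symmetrizable Kac-Moody algebras, uniqueness theorems for structures
given by universal formulas were obtained by Appel and Toledano Laredo
\cite{ATL}. Drinfeld first computes the cohomology of all cochains and then
passes to invariant ones by complete reducibility. We follow him in the first
step. The second is not available to us, since the cochains are infinite sums and
do not form modules in the category $\mathcal O$. We replace it by two inductions
on the height of roots, which reduce everything to identities in rank two.

Here is a plan of the paper. Section~\ref{sec:KM} fixes notation and states what
we need from \cite{CSY}. Section~\ref{sec:complex} introduces the deformation
complex and computes the cohomology of all cochains. The two inductions are
carried out in Section~\ref{sec:tensors}, and the deformations are classified in
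Section~\ref{sec:rigidity}. Section~\ref{sec:balanced}, which depends only on
Section~\ref{sec:KM}, treats balanced categories.

\section{Kac-Moody algebras and integrable modules}\label{sec:KM}

The ground field is $\C$. Throughout, $I$ is a finite set and
$A=(a_{ij})_{i,j\in I}$ is an indecomposable generalized Cartan matrix.

Let $P^\vee$ be a free abelian group of rank $2|I|-\operatorname{rank}A$ with a
basis containing elements $h_i$ $(i\in I)$. Put $\h=\C\otimes P^\vee$ and
$P=\Hom(P^\vee,\Z)$. Choose linearly independent $\al_j\in P$ with
$\al_j(h_i)=a_{ij}$, and $\omega_j\in P$ with $\omega_j(h_i)=\delta_{ij}$. Let
$Q=\sum_i\Z\al_i$, and let $P^+$ be the set of dominant elements of $P$. It
generates the group $P$.

Let $\tilde\g$ be the Lie algebra generated by the abelian Lie algebra $\h$ and by
$e_i,f_i$ $(i\in I)$, with relations
\[
[e_i,f_j]=\delta_{ij}h_i,\qquad [h,e_i]=\al_i(h)e_i,\qquad [h,f_i]=-\al_i(h)f_i .
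\]
The Kac-Moody algebra $\g=\n^-\oplus\h\oplus\n^+=\bigoplus_{\gamma\in Q}\g_\gamma$
is its quotient by the largest ideal meeting $\h$ trivially. Its center is
$\z=\bigcap_i\ker\al_i$, and $\dim\z$ is the corank of $A$. By
\cite[Lemma~1.5]{K}, for $\gamma>0$ the maps
\begin{equation}\label{eq:inj}
\mathbf f=(\ad f_j)_j:\g_\gamma\to\bigoplus_j\g_{\gamma-\al_j},\qquad
\mathbf e=(\ad e_i)_i:\g_{-\gamma}\to\bigoplus_i\g_{\al_i-\gamma}
\end{equation}
are injective. For $i\ne j$ the spaces $\g_{\pm(\al_i+\al_j)}$ are spanned by
$E=[e_i,e_j]$ and $F=[f_j,f_i]$, and
\begin{equation}\label{eq:EF}
[f_i,E]=-a_{ij}e_j,\quad [f_j,E]=a_{ji}e_i,\quad
[e_i,F]=a_{ij}f_j,\quad [e_j,F]=-a_{ji}f_i .
\end{equation}

\begin{lem}\label{lem:sym}
For $k=1,2$, the space
$\Sigma_k=\{\,c\in\C^I\mid c_ia_{ij}^k=c_ja_{ji}^k\text{ for all }i,j\,\}$
has dimension $1$ if $A$ is symmetrizable, and is zero otherwise.
\end{lem}

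\begin{proof}
Along an edge of the Dynkin diagram we have $c_j=(a_{ij}/a_{ji})^kc_i$, with
$a_{ij}/a_{ji}>0$. The diagram is connected, so $\Sigma_k$ is either zero or
spanned by a vector with positive entries. Positive vectors in $\Sigma_1$ are the
symmetrizations of $A$, and their entrywise squares are the positive vectors in
$\Sigma_2$.
\end{proof}

For $\la\in P^+$, let $L(\la)$ be the irreducible module with highest weight
vector $v_\la$ of weight $\la$. Let $x\mapsto x^*$ be the conjugate-linear
anti-involution of $\g$ which exchanges $e_i$ with $f_i$ and fixes $P^\vee$. The
following holds for every $A$.

\begin{thm}[{\cite[Proposition 4.2 and Corollary 5.2]{CSY}}]\label{thm:CSY}
\mbox{}
\begin{itemize}
\item[(1)] For $\la\in P^+$, the module $L(\la)$ has a positive definite Hermitian
form for which $x^*$ is adjoint to $x$, for all $x\in\g$.
\item[(2)] If $x$ is a nonzero root vector, then $[x,x^*]\ne0$.
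\end{itemize}
\end{thm}

Let $\Cat$ be the category of those modules in the category $\mathcal O$ of
\cite[\S9.1]{K} which are direct sums of modules $L(\la)$, $\la\in P^+$. A tensor
product of two of them is integrable, lies in $\mathcal O$, and carries a form as
in (1). By taking orthogonal complements in the weight spaces we see that it lies
in $\Cat$. Thus $\Cat$ is a semisimple tensor category, in which the sums are
usually infinite and duals need not exist.

\begin{lem}\label{lem:mult}
Let $\la=\la_1+\cdots+\la_n$ with $\la_r\in P^+$. The constituents of
$L(\la_1)\otimes\cdots\otimes L(\la_n)$ have highest weights $\le\la$. The highest
weight $\la$ occurs once, and the highest weight $\la-\al_i$ occurs
$\max\{k-1,0\}$ times, where $k$ is the number of $r$ with $\la_r(h_i)>0$.
\end{lem}

\begin{proof}
The weight spaces of weights $\la$ and $\la-\al_i$ have dimensions $1$ and $k$,
and $e_i$ maps the second onto the first if $k>0$.
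\end{proof}

\section{The deformation complex}\label{sec:complex}

For $n\ge1$ and $\gamma\in Q$, let $D^n_\gamma$ be the space of linear
endomorphisms of $V_1\otimes\cdots\otimes V_n$ which are natural in
$V_1,\dots,V_n\in\Cat$ and which add $\gamma$ to weights. By semisimplicity,
\[
D^n_\gamma=\prod_{\la_1,\dots,\la_n\in P^+}
\End\bigl(L(\la_1)\otimes\cdots\otimes L(\la_n)\bigr)_\gamma .
\]
Put $D^n=\bigoplus_\gamma D^n_\gamma$ and $D^0=\C$. Subscripts show how tensor
factors are grouped. For instance, if $u\in D^2$, then $u_{12,3}\in D^3$ is the
value of $u$ on the pair $(V_1\otimes V_2,V_3)$. The differential is
\[
du=1\otimes u+\sum_{k=1}^n(-1)^ku_{1,\dots,k(k+1),\dots,n+1}
+(-1)^{n+1}u\otimes1\qquad(u\in D^n).
\]
An element $x\in\g$ acts on $D^n$ by the commutator with its diagonal action. We
write $x\cdot u$ for this action, which commutes with $d$. The invariants
$C^n=(D^n)^\g\subseteq D^n_0$ form the \emph{Davydov-Yetter complex} of $\Cat$,
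and we denote its cohomology by $H^n(\Cat)$. Let
$\Alt=\frac1{n!}\sum_{\pi}\operatorname{sgn}(\pi)\pi$ be the antisymmetrization on
$D^n$. It also commutes with $\g$.

We shall use the completed tensor powers
\[
T^n=\bigoplus_{\gamma\in Q}T^n_\gamma,\qquad
T^n_\gamma=\prod_{\beta_1+\cdots+\beta_n=\gamma}
\g_{\beta_1}\otimes\cdots\otimes\g_{\beta_n}.
\]
The components of $\varphi\in T^n$ are written $\varphi(\beta_1,\dots,\beta_n)$.
Only finitely many of them act nontrivially on a given vector of
$V_1\otimes\cdots\otimes V_n$, so there is a map of $\g$-modules $T^n\to D^n$. Its
image consists of cocycles. Let $\La^n=\bigoplus_\gamma\La^n_\gamma$ be the space
of skew-symmetric tensors in $T^n$; thus $\La^1=\g$.

The next statement is an analogue of a computation in \cite{D2}. Its proof uses
the algebra of matrix coefficients, which was studied in the symmetrizable case by
Kac and Peterson \cite{KP}.

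\begin{prop}\label{prop:HKR}
The map $T^n\to D^n$ is injective, and $\Alt\circ\, d=0$. If $u\in D^n_\gamma$ is
a cocycle, then $\Alt u\in\La^n_\gamma$ and $u-\Alt u\in d(D^{n-1}_\gamma)$.
\end{prop}

\begin{proof}
We write $V^\vee$ for the graded dual of a graded space $V$. Let
$R\subseteq U(\g)^*$ be the span of the functions $c_{\xi,v}(a)=\xi(av)$, for
$V\in\Cat$, $v\in V$ and $\xi\in V^\vee$. It is a commutative algebra with
augmentation $\varepsilon(c)=c(1)$. By the density theorem,
$R=\bigoplus_{\la\in P^+}L(\la)^\vee\otimes L(\la)$. Give $c_{\xi,v}$ the degree
$\nu-\mu$ when $v\in V_\mu$ and $\xi\in(V_\nu)^*$. The pairing
\[
\langle u,c_{\xi_1,v_1}\otimes\cdots\otimes c_{\xi_n,v_n}\rangle
=(\xi_1\otimes\cdots\otimes\xi_n)\bigl(u(v_1\otimes\cdots\otimes v_n)\bigr)
\]
identifies $D^n_\gamma$ with the full dual of $(R^{\otimes n})_\gamma$. It
identifies $d$ with the dual of the bar differential which computes
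$\operatorname{Tor}^R(\C,\C)$.

The coalgebra isomorphism $U(\g)\cong U(\n^-)\otimes U(\h)\otimes U(\n^+)$ embeds
$R$ in the algebra
\[
R'=U(\n^-)^\vee\otimes\C[P]\otimes U(\n^+)^\vee .
\]
Here $U(\n^\pm)^\vee$ is a connected graded polynomial algebra whose space of
indecomposables is $(\n^\pm)^\vee$. Let $\xi_\la\in L(\la)^\vee$ be dual to
$v_\la$. Then $c_{\xi_\la,v_\la}=e^\la\in\C[P]$, and we claim that $R'$ is obtained
from $R$ by inverting these elements. Indeed, $e^{-\la}c_{\xi,v_\la}$ lies in
$U(\n^-)^\vee$, and its restriction to $\n^-$ is $y\mapsto\xi(yv_\la)$. If a root
vector $y\in\n^-$ is killed by all these functionals, then $\la([y^*,y])=0$ for
all $\la\in P^+$, so $y=0$ by Theorem~\ref{thm:CSY}(2). The restrictions therefore
span $(\n^-)^\vee$, and the elements $e^{-\la}c_{\xi,v_\la}$ generate
$U(\n^-)^\vee$. Likewise the elements $e^{-\la}c_{\xi_\la,v}$ generate
$U(\n^+)^\vee$, because $\xi_\la(xx^*v_\la)=\la([x,x^*])$ for a root vector
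$x\in\n^+$. This proves the claim.

Since $\varepsilon(e^\la)=1$, the localization changes neither
$\operatorname{Tor}(\C,\C)$ nor the cotangent space $\m/\m^2$, where
$\m=\ker\varepsilon$. So restriction to $\g$ identifies $\m/\m^2$ with $\g^\vee$.
Hence $T^n_\gamma$ is exactly the space of those elements of $D^n_\gamma$ which
are derivations at $\varepsilon$ in each variable.

As $R'$ is a localization of a polynomial algebra, the Koszul resolution shows that
$\operatorname{Tor}^R(\C,\C)$, with the shuffle product, is the exterior algebra on
$\operatorname{Tor}_1^R(\C,\C)=\g^\vee$ (cf.\ \cite[\S3.2]{Lo}). In other words,
the antisymmetrization of $c_1\otimes\cdots\otimes c_n$ is a cycle, its class
depends only on the restrictions of the $c_k$ to $\g$, and such classes span the
homology. The first of these facts gives $\Alt\circ\,d=0$. The second gives
$\Alt u\in\La^n_\gamma$ for a cocycle $u$. By the third, the cocycle $u-\Alt u$
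vanishes on all cycles, and so it is a coboundary.
\end{proof}

\section{Invariant tensors and cocycles}\label{sec:tensors}

We write $x_1\wedge\cdots\wedge x_n=n!\Alt(x_1\otimes\cdots\otimes x_n)$, and
$\iota_\al$ for the contraction of $\bigwedge^n\h$ with $\al\in\h^*$. For
$\psi\in\bigwedge^n\h$ we have
\begin{equation}\label{eq:contract}
e_i\cdot\psi=-e_i\wedge\iota_{\al_i}\psi,\qquad
f_i\cdot\psi=f_i\wedge\iota_{\al_i}\psi .
\end{equation}

\begin{prop}\label{prop:inv}
There is an exact sequence $0\to\bigwedge^3\z\to(\La^3)^\g\to\Sigma_2$. In
particular, $(\La^3)^\g=\bigwedge^3\z$ if $A$ is not symmetrizable.
\end{prop}

\begin{proof}
Let $\varphi\in(\La^3)^\g\subseteq\La^3_0$. Define the height of the component
$\varphi(\beta_1,\beta_2,\beta_3)$ to be $\frac12\sum_k|\hgt\beta_k|$. Then
\[
\varphi=\varphi_0+\sum_iu_i\wedge e_i\wedge f_i+(\text{components of height}\ge2)
\]
with $\varphi_0\in\bigwedge^3\h$ and $u_i\in\h$. By \eqref{eq:contract}, the
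component $(\al_i,0,0)$ of the equation $e_i\cdot\varphi=0$ reads
$\iota_{\al_i}\varphi_0=h_i\wedge u_i$. Contracting once more with $\al_i$ gives
$2u_i=\al_i(u_i)h_i$. So $u_i=c_ih_i$ for a scalar $c_i$, and
$\iota_{\al_i}\varphi_0=0$ for all $i$. Thus $\varphi_0\in\bigwedge^3\z$.

Let $i\ne j$ with $a_{ij}\neq0$, and let $x$ be the coefficient of
$E\wedge f_i\wedge f_j$ in $\varphi$. Consider the coefficient of
$e_j\wedge f_i\wedge f_j$ in $f_i\cdot\varphi$ and that of $e_i\wedge f_i\wedge f_j$
in $f_j\cdot\varphi$. As $\al_i-\al_j$ is not a root, \eqref{eq:EF} gives
\[
a_{ij}x+a_{ji}c_j=0,\qquad a_{ji}x+a_{ij}c_i=0 .
\]
Hence $c_ia_{ij}^2=c_ja_{ji}^2$, and $\varphi\mapsto(c_i)$ is a map to $\Sigma_2$.
It vanishes on $\bigwedge^3\z$.

Suppose that all $c_i$ are zero. After subtracting $\varphi_0$ we may assume that
$\varphi$ has no components of height $\le1$, and we must show that $\varphi=0$.
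Let $m\ge2$, and assume that the components of height $<m$ vanish. Up to the order
of the factors, a component of height $m$ has one of the forms
\[
\varphi(\al,-\beta,-\gamma),\qquad \varphi(-\al,\beta,\gamma),\qquad
\varphi(\al,0,-\al),
\]
where $\al,\beta,\gamma$ are positive roots and $\hgt\al=m$.

The component $(\al-\al_j,-\beta,-\gamma)$ of $f_j\cdot\varphi$ is the sum of
$(\ad f_j\otimes1\otimes1)\varphi(\al,-\beta,-\gamma)$ and of two terms which come
from components of height $m-1$. By \eqref{eq:inj}, the components of the first
form vanish. The same argument with the $e_i$ disposes of the second form.
Finally, the component $(\al-\al_j,0,-\al)$ of $f_j\cdot\varphi$ is the sum of
$(\ad f_j\otimes1\otimes1)\varphi(\al,0,-\al)$ and of terms which come from
$\varphi(\al-\al_j,\al_j,-\al)$ and $\varphi(\al-\al_j,0,\al_j-\al)$. We already
know that these two vanish. So \eqref{eq:inj} gives $\varphi(\al,0,-\al)=0$, and
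the induction is complete.
\end{proof}

For $r\in\La^2$, let $\partial r:\g\to\La^2$ be the map $x\mapsto x\cdot r$.

\begin{prop}\label{prop:cocycle}
Let $\delta:\g\to\La^2$ be a Lie algebra $1$-cocycle with $\delta(\h)=0$. Then
$\delta=\partial r$ for some $r\in\La^2_0$.
\end{prop}

\begin{proof}
The hypotheses imply that $\delta$ preserves weights and that
\begin{equation}\label{eq:ij}
e_i\cdot\delta(f_j)=f_j\cdot\delta(e_i)\qquad(i,j\in I).
\end{equation}
By skew-symmetry, $\delta(e_i)$ and $\delta(f_j)$ are determined by the components
\[
p_i(\gamma)=\delta(e_i)(\gamma,\al_i-\gamma),\qquad
q_j(\gamma)=\delta(f_j)(\gamma-\al_j,-\gamma),
\]
where $\gamma$ runs over the positive roots. We say that these have \emph{level}
$\hgt\gamma$. We shall remove one level at a time by subtracting coboundaries.

Up to terms of level $\ge2$ we have $\delta(e_i)=e_i\wedge u_i$ and
$\delta(f_i)=v_i\wedge f_i$ with $u_i,v_i\in\h$. The component $(0,0)$ of
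\eqref{eq:ij} for $j=i$ gives $(v_i-u_i)\wedge h_i=0$. The coboundary
$\partial(e_i\wedge f_i)$ has $(u_i,v_i)=(h_i,-h_i)$ and no other terms of level
$1$. So we may assume that $u_i=v_i$ for all $i$.

We claim that $s_{ij}=\al_i(u_j)+\al_j(u_i)$ is zero. For $i=j$ this is the
component $(\al_i,-\al_i)$ of \eqref{eq:ij}. Let $i\ne j$. If $a_{ij}=0$, it is the
component $(\al_i,-\al_j)$. Otherwise put $\gamma=\al_i+\al_j$ and write
\begin{alignat*}{2}
p_i(\gamma)&=x_i\,E\otimes f_j,&\qquad p_j(\gamma)&=x_j\,E\otimes f_i,\\
q_i(\gamma)&=y_i\,e_j\otimes F,& q_j(\gamma)&=y_j\,e_i\otimes F .
\end{alignat*}
By \eqref{eq:EF}, the component $(\al_j,-\al_j)$ of \eqref{eq:ij} for the pair
$(i,i)$ gives $y_i=-x_i$, and similarly $y_j=-x_j$. The component $(\al_i,-\al_j)$
for the pair $(i,j)$ and the component $(\al_j,-\al_i)$ for the pair $(j,i)$ give
\[
s_{ij}=a_{ij}y_j-a_{ji}x_i,\qquad s_{ij}=a_{ij}x_j-a_{ji}y_i .
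\]
Adding these proves the claim. As the $\al_i$ are linearly independent, there is
therefore an $r_0\in\bigwedge^2\h$ with $\iota_{\al_i}r_0=-u_i$ for all $i$. By
\eqref{eq:contract}, $\delta-\partial r_0$ has no components of level $1$.

Now let $m\ge2$, and suppose that $\delta$ has no components of level $<m$. For a
root $\gamma$ of height $m$, the component $(\gamma-\al_j,\al_i-\gamma)$ of
\eqref{eq:ij} reads
\[
(1\otimes\ad e_i)\,q_j(\gamma)=(\ad f_j\otimes1)\,p_i(\gamma),
\]
since the other two terms come from level $m-1$. With $p=(p_i(\gamma))_i$ and
$q=(q_j(\gamma))_j$, this says that $(1\otimes\mathbf e)q=(\mathbf f\otimes1)p$. A
tensor which lies in the images of both $1\otimes\mathbf e$ and $\mathbf f\otimes1$
lies in that of $\mathbf f\otimes\mathbf e$. By \eqref{eq:inj} we obtain
$r_\gamma\in\g_\gamma\otimes\g_{-\gamma}$ with
\[
p=(1\otimes\mathbf e)r_\gamma,\qquad q=(\mathbf f\otimes1)r_\gamma .
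\]
Subtracting $\sum_{\hgt\gamma=m}\partial(r_\gamma-r_\gamma^{21})$ removes level $m$
and otherwise changes only level $m+1$. The sum of all the tensors used in this
process is an element $r\in\La^2_0$. The cocycle $\delta-\partial r$ vanishes on
generators of $\g$, so it is zero.
\end{proof}

\begin{lem}\label{lem:module}
Let $a_i\in D^1_{\al_i}$ and $b_i\in D^1_{-\al_i}$ $(i\in I)$ satisfy
$e_i\cdot b_j-f_j\cdot a_i\in\g$ for all $i,j$. Then there are $w\in D^1_0$ and
scalars $k_i$ such that $a_i=e_i\cdot w$ and $b_i=f_i\cdot w+k_if_i$.
\end{lem}

\begin{proof}
Comparing weights, we have $[e_i,b_j]+[a_i,f_j]=\delta_{ij}z_i$ with $z_i\in\h$.
For $\la\in P^+$, the subspace $\bigoplus_kL(\la)_{\la-k\al_i}$ has the basis
$f_i^kv_\la$, $0\le k\le\la(h_i)$, and it is stable under $e_i,f_i,a_i,b_i$. The
trace of $z_i$ on it is therefore zero, which means that
$2\la(z_i)=\la(h_i)\al_i(z_i)$. Hence $z_i=k_ih_i$ for a scalar $k_i$. Replacing
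$b_i$ by $b_i-k_if_i$, we may assume that $z_i=0$.

Let $L=L(\la)$ and $\epsilon^2=0$. Together with $\h$, the operators
$e_i+\epsilon a_i$ and $f_i+\epsilon b_i$ define an action of $\tilde\g$ on
$L\oplus\epsilon L$. The submodule generated by $v_\la$ maps onto $L$. It is a
highest weight module, so it does not contain $\epsilon v_\la$, and it meets the
simple submodule $\epsilon L$ trivially. Thus it is the image of a homomorphism
$v\mapsto v-\epsilon w_\la v$, where $w_\la\in\End(L)_0$. This means that
$a_i=[e_i,w_\la]$ and $b_i=[f_i,w_\la]$ on $L$. Take $w=(w_\la)_\la$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

\begin{thm}\label{thm:H3}
Antisymmetrization induces an isomorphism $H^3(\Cat)\cong(\La^3)^\g$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:HKR} the map is well defined. It is onto, since an element
of $(\La^3)^\g$ is an invariant cocycle fixed by $\Alt$.

Let $u\in C^3$ be a cocycle with $\Alt u=0$. Then $u=dJ$ for some $J\in D^2_0$, and
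we have to make $J$ invariant. For $x\in\g$ we have $d(x\cdot J)=x\cdot u=0$. So
$x\mapsto\Alt(x\cdot J)$ takes values in $\La^2$, and it is a $1$-cocycle vanishing
on $\h$. By Proposition~\ref{prop:cocycle} it equals $\partial r$ with
$r\in\La^2_0$. As $dr=0$, we may replace $J$ by $J-r$ and assume that
$\Alt(x\cdot J)=0$ for all $x$.

Proposition~\ref{prop:HKR} now gives $a_i\in D^1_{\al_i}$ and $b_i\in D^1_{-\al_i}$
with $e_i\cdot J=da_i$ and $f_i\cdot J=db_i$. We have
\[
d(e_i\cdot b_j-f_j\cdot a_i)=[e_i,f_j]\cdot J=0 .
\]
Since $d$ is zero on $D^0$, the same proposition shows that
$e_i\cdot b_j-f_j\cdot a_i\in\La^1=\g$. Let $w$ be as in Lemma~\ref{lem:module}. As
$df_i=0$, the element $J-dw$ is killed by all $e_i$ and $f_i$. Therefore
$J-dw\in C^2$, and $u=d(J-dw)$.
\end{proof}

A \emph{formal deformation} of $\Cat$ is an element $\Phi\in1+\hbar C^3[[\hbar]]$
which satisfies the pentagon equation
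\[
\Phi_{1,2,34}\,\Phi_{12,3,4}=(1\otimes\Phi)\,\Phi_{1,23,4}\,(\Phi\otimes1).
\]
It is the associativity constraint of a tensor category over $\C[[\hbar]]$ with the
same objects and tensor product multiplicities as $\Cat$. For
$J\in1+\hbar D^2_0[[\hbar]]$, put
\[
\Phi^J=(1\otimes J)\,J_{1,23}\,\Phi\,J_{12,3}^{-1}\,(J\otimes1)^{-1}.
\]
The deformations $\Phi$ and $\Phi^J$ are called \emph{equivalent} when
$J\in1+\hbar C^2[[\hbar]]$. A deformation equivalent to $1$ is \emph{trivial}.

There are two known families. First, $\z$ acts on each $L(\la)$ by scalars, and
$\exp\psi$ is a formal deformation for every
$\psi\in\hbar(\bigwedge^3\z)[[\hbar]]$. Second, let $A$ be symmetrizable, and let
$\Omega\in T^2_0$ be the invariant symmetric tensor dual to a nondegenerate
invariant form on $\g$. Fix an even Drinfeld associator
$\phi(X,Y)=1+\frac1{24}[X,Y]+\cdots$, which exists by \cite{D3}. Then
$\Phi_t=\phi(\sqrt t\,\Omega^{12},\sqrt t\,\Omega^{23})$ is a power series in $t$,
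and it is a formal deformation for every $t\in\hbar\C[[\hbar]]$.

We can now prove our main result.

\begin{thm}\label{thm:main}
Let $\Phi$ be a formal deformation of $\Cat$.
\begin{itemize}
\item[(1)] If $A$ is not symmetrizable, then $\Phi$ is equivalent to $\exp\psi$ for
a unique $\psi\in\hbar(\bigwedge^3\z)[[\hbar]]$. In particular, $\Phi$ is trivial
if $A$ has corank at most $2$.
\item[(2)] If $A$ is symmetrizable, then $\Phi$ is equivalent to $\Phi_t\exp\psi$
for some $t\in\hbar\C[[\hbar]]$ and $\psi\in\hbar(\bigwedge^3\z)[[\hbar]]$.
\end{itemize}
\end{thm}

\begin{proof}
(1) Suppose that $\Phi\equiv\exp\psi+\hbar^ku\pmod{\hbar^{k+1}}$ with $k\ge1$ and
$u\in C^3$. Comparing the pentagon equations for $\Phi$ and $\exp\psi$ gives
$du=0$. By Theorem~\ref{thm:H3} and Proposition~\ref{prop:inv}, we have
$u=\psi_k+dJ_k$ with $\psi_k\in\bigwedge^3\z$ and $J_k\in C^2$. For
$J=1-\hbar^kJ_k$ we get
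\[
\Phi^J\equiv\exp(\psi+\hbar^k\psi_k)\pmod{\hbar^{k+1}} .
\]
We start with $k=1$ and $\psi=0$ and iterate. The product of the successive
elements $J$ converges $\hbar$-adically, and this proves existence.

Let $\overline\Phi(\la,\mu,\nu)$ be the scalar by which $\Phi$ acts on
$v_\la\otimes v_\mu\otimes v_\nu$. Replacing $\Phi$ by $\Phi^J$, for any
$J\in1+\hbar D^2_0[[\hbar]]$, adds to $\log\overline\Phi$ a coboundary on the
commutative monoid $P^+$. This does not change $\Alt\log\overline\Phi$. For
$\Phi=\exp\psi$ the latter is the trilinear form $\psi$, so $\psi$ is unique.

(2) The element $[\Omega^{12},\Omega^{23}]$ is the tensor of structure constants of
$\g$ with all indices raised. It lies in $(\La^3)^\g$ and has a nonzero component
in $\g_{\al_i}\otimes\h\otimes\g_{-\al_i}$. By Proposition~\ref{prop:inv} and
Lemma~\ref{lem:sym}, it spans $(\La^3)^\g$ modulo $\bigwedge^3\z$. For $c\in\C$ we
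have
\[
\Phi_{t+c\hbar^k}\equiv\Phi_t+\tfrac c{24}\hbar^k[\Omega^{12},\Omega^{23}]
\pmod{\hbar^{k+1}},
\]
so the induction of (1) applies, with $t$ corrected at each step as well.
\end{proof}

\begin{example}
The matrix
\[
\begin{pmatrix}2&-1&-1\\-1&2&-1\\-2&-1&2\end{pmatrix}
\]
is invertible and not symmetrizable, so its category $\Cat$ has only trivial formal
deformations. Its subalgebras of rank two, of types $A_2$, $A_2$ and $B_2$, can all
be quantized.
\end{example}

Let us spell out what the theorem says about bialgebras. Suppose that a bialgebra
over $\C[[\hbar]]$, possibly with a completed coproduct, has property (i) of the
Introduction. By this we mean that it acts on flat deformations $V_\hbar$ of the
modules $V\in\Cat$, with the same weight spaces and the same morphisms, and that
there are natural weight-preserving isomorphisms
$J:(V\otimes W)_\hbar\to V_\hbar\otimes W_\hbar$ congruent to $1$ modulo $\hbar$.
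Then $J\in1+\hbar D^2_0[[\hbar]]$. Transporting the associativity constraint by $J$
gives a formal deformation $\Phi$ with $\Phi^J=1$.

\begin{cor}\label{cor:bialgebra}
Let $A$ be nonsymmetrizable. If a formal deformation $\Phi$ satisfies $\Phi^J=1$
for some $J\in1+\hbar D^2_0[[\hbar]]$, then it is trivial. Thus the modules
$V_\hbar$ over a bialgebra with property {\rm(i)} form a tensor category equivalent
to the undeformed one.
\end{cor}

\begin{proof}
By the proof of uniqueness in Theorem~\ref{thm:main}(1), the tensor attached to
$\Phi$ is $\psi=\Alt\log\overline\Phi=\Alt\log\overline{\Phi^J}=0$.
\end{proof}

The quasi-classical counterpart needs no hypothesis on modules.

\begin{cor}
Let $A$ be nonsymmetrizable, and let $\delta$ be a Lie bialgebra structure on $\g$
with $\delta(\h)=0$. Then $\delta=\partial r$ for a solution $r\in\La^2_0$ of the
classical Yang-Baxter equation.
\end{cor}

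\begin{proof}
By Proposition~\ref{prop:cocycle}, $\delta=\partial r$ with $r\in\La^2_0$. Each
component of
\[
\varphi=[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}]\in\La^3_0
\]
is a finite sum. So the usual computation \cite{D1} applies, and the co-Jacobi
identity says that $\varphi$ is invariant. By Proposition~\ref{prop:inv}, $\varphi$
equals its component $\varphi(0,0,0)$. This is zero because $\h$ is abelian.
\end{proof}

\section{Balanced tensor categories}\label{sec:balanced}

In this section there is no formal parameter. Let $\mathcal B$ be a $\C$-linear
braided monoidal category \emph{with the fusion rules of $\g$}. This means that
$\mathcal B$ equals $\Cat$ as a linear category, that its tensor product commutes
with direct sums, and that the products of its simple objects $X_\la$
$(\la\in P^+)$ decompose in the same way as those of the $L(\la)$. We omit the
associativity constraint from the notation. Let $\sigma$ be the braiding, and put
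$M_{X,Y}=\sigma_{Y,X}\sigma_{X,Y}$. The hexagon axioms give
\begin{equation}\label{eq:hex}
M_{X\otimes Y,Z}=(1\otimes\sigma_{Z,Y})(M_{X,Z}\otimes1)(1\otimes\sigma_{Y,Z}).
\end{equation}
We assume that $\mathcal B$ is \emph{balanced}: there is an automorphism $\theta$
of the identity functor with
$\theta_{X\otimes Y}=M_{X,Y}(\theta_X\otimes\theta_Y)$. For a Drinfeld-Jimbo
algebra, $\theta$ comes from the quantum Casimir operator.

Let $\theta(\la)$ be the scalar by which $\theta$ acts on $X_\la$. On the summand
$X_{\la+\mu}$ of $X_\la\otimes X_\mu$, the operator $M$ is the scalar $b(\la,\mu)$
defined by
\begin{equation}\label{eq:quad}
\theta(\la+\mu)=\theta(\la)\theta(\mu)b(\la,\mu).
\end{equation}
By \eqref{eq:hex}, $b$ is multiplicative in each variable, so it extends to a
symmetric bicharacter of $P$. For $\la\in P$, put
$\theta(\la)=\theta(\la+\mu)\theta(\mu)^{-1}b(\la,\mu)^{-1}$, where $\mu$ and
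$\la+\mu$ are dominant. This does not depend on $\mu$, and \eqref{eq:quad} then
holds on all of $P$.

We only need to look at the two highest summands of tensor products. These also
play the main role in the study of invariant $2$-cocycles in \cite{NT}.

\begin{lem}\label{lem:t}
For each $i$ there is $t_i\in\C^\times$ with $b(\la,\al_i)=t_i^{\la(h_i)}$ for all
$\la\in P$. If $A$ is not symmetrizable, then each $t_i$ is a root of unity.
\end{lem}

\begin{proof}
Let $\omega=\omega_i$, and let $\nu\in P^+$ satisfy $\nu(h_i)=0$. Take
$X=Y=X_\omega$ and $Z=X_\nu$ in \eqref{eq:hex}. By Lemma~\ref{lem:mult}, the object
$X_{2\omega+\nu-\al_i}$ occurs once in the product of $X,Y,Z$ in any order. It
occurs in $X_{2\omega-\al_i}\otimes X_\nu$, so the left side of \eqref{eq:hex} acts
on it by $b(2\omega-\al_i,\nu)$. It also occurs in $X_{\omega+\nu}\otimes X_\omega$
and in $X_\omega\otimes X_{\omega+\nu}$, so the right side acts by
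$b(\omega,\nu)^2$. Hence $b(\nu,\al_i)=1$. Such $\nu$ generate the group
$\{\la\in P\mid\la(h_i)=0\}$, and the first assertion follows with
$t_i=b(\omega_i,\al_i)$.

The symmetry of $b$ gives $t_i^{a_{ij}}=t_j^{a_{ji}}$. So
$(\chi(t_i))_i\in\Sigma_1$ for every group homomorphism
$\chi:\C^\times\to\mathbb Q$. If $A$ is not symmetrizable, then $t_i$ is killed by
every $\chi$ by Lemma~\ref{lem:sym}, and so it has finite order.
\end{proof}

The next lemma excludes roots of unity by means of semisimplicity, in the spirit of
the reconstruction theorems for the classical types \cite{KW,TW}. The braid group
representation which appears in its proof is the Burau representation.

\begin{lem}\label{lem:Burau}
If $t_i$ is a root of unity, then $t_i=1$ and $\theta(-\al_i)=1$.
\end{lem}

\begin{proof}
Write $\omega,\al,t$ for $\omega_i,\al_i,t_i$, and put $X=X_\omega$ and
$\kappa=\theta(-\al)$. For $n\ge2$, the space
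$W_n=\Hom(X_{n\omega-\al},X^{\otimes n})$ has dimension $n-1$ by
Lemma~\ref{lem:mult}.

Let $\sigma_{X,X}$ act on the summands $X_{2\omega}$ and $X_{2\omega-\al}$ of
$X\otimes X$ by $a$ and $-as$, so that $a^2=b(\omega,\omega)$. For $1\le k<n$, let
$p_k$ be the operator on $W_n$ induced by the projection of the factors $k,k+1$
onto $X_{2\omega-\al}$. By Lemma~\ref{lem:mult}, $p_k$ is an idempotent of rank
one, $p_kp_l=0$ for $|k-l|\ge2$, and the remaining summands of $X\otimes X$ do not
contribute to $W_n$. So the $k$th braiding, divided by $a$, acts on $W_n$ as
\[
g_k=1-(1+s)p_k .
\]
The full twist on $X^{\otimes n}$ is
$\theta_{X^{\otimes n}}(\theta_X^{-1})^{\otimes n}$. By \eqref{eq:quad} this gives
\begin{equation}\label{eq:twist}
(g_1\cdots g_{n-1})^n=t^{-n}\kappa\qquad\text{on }W_n .
\end{equation}
For $n=2$ we get $s^2=t^{-2}\kappa$. For $n=3$, taking determinants gives
$s^6=t^{-6}\kappa^2$. Hence $\kappa=s^2t^2=1$. In particular, $s$ is a root of
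unity.

We have $p_1\ne p_2$ on $W_3$. Otherwise $p_1=p_2=p_3$ on $W_4$, which contradicts
$p_1p_3=0$. The naturality of the braiding gives $g_1g_2p_1=p_2g_1g_2$, so
$s\ne-1$. Let $\tau$ be the trace of $p_1p_2$ on $W_3$. Then
\[
0=g_1g_2g_1-g_2g_1g_2=(1+s)\bigl(s-(1+s)^2\tau\bigr)(p_1-p_2),
\]
and $\tau=s/(1+s)^2$. Only the summands $X_{3\omega}$ and $X_{3\omega-\al}$ of three
adjacent factors contribute to $W_n$. Therefore $p_kp_{k+1}p_k=\tau p_k$ on every
$W_n$.

Write $p_k=\xi_k(\cdot)\,w_k$ with $w_k\in W_n$ and $\xi_k\in W_n^*$. The matrix
$G_n=(\xi_k(w_l))_{k,l<n}$ is tridiagonal, its diagonal entries are $1$, and
$\xi_k(w_{k+1})\xi_{k+1}(w_k)=\tau$. By induction,
\[
\det G_n=\frac{1+s+\cdots+s^{n-1}}{(1+s)^{n-1}} .
\]
Suppose that $s\ne1$, and let $n$ be its order. Then $\det G_n=0$ and
$\det G_{n+1}\ne0$. Decomposing the first $n$ factors of $X^{\otimes(n+1)}$ gives
$W_{n+1}\cong W_n\oplus\C$, where $p_1,\dots,p_{n-1}$ act as before on $W_n$ and by
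zero on $\C$. The vectors $w_1,\dots,w_{n-1}$ of $W_{n+1}$ thus lie in $W_n$, and
the functionals $\xi_1,\dots,\xi_{n-1}$ vanish on $\C$. Both families are linearly
independent, since $G_{n+1}$ is invertible. They are therefore bases of $W_n$ and
$W_n^*$, contrary to $\det G_n=0$.

So $s=1$ and $g_k^2=1$. The braid relation gives $(g_1g_2)^3=1$, and $t^3=1$ by
\eqref{eq:twist}. Since also $t^2=1$, we conclude that $t=1$.
\end{proof}

\begin{thm}\label{thm:balanced}
Let $A$ be nonsymmetrizable, and let $\mathcal B$ be a balanced braided category
with the fusion rules of $\g$. Then there is a symmetric bicharacter $b$ of $P/Q$
such that
\[
\sigma_{X_\mu,X_\la}\,\sigma_{X_\la,X_\mu}=b(\la,\mu)\operatorname{id}
\qquad(\la,\mu\in P^+).
\]
In particular, after its generators are rescaled, the braid group acts on
$X_\la^{\otimes n}$ through the symmetric group.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:t} and~\ref{lem:Burau}, $b$ factors through $P/Q$ and
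$\theta(-\al_i)=1$ for all $i$. By \eqref{eq:quad}, the function $\theta$ is
constant on the cosets of $Q$. So $\theta$ acts by $\theta(\la+\mu)$ on every
summand of $X_\la\otimes X_\mu$, and $M_{X_\la,X_\mu}$ is the scalar $b(\la,\mu)$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:balanced} is not a reconstruction theorem. We have not shown that
$\mathcal B$ is equivalent to $\Cat$ with its constraints rescaled on $P/Q$. For
monoidal structures which are not balanced and braided, our results cover only the
formal deformations of $\Cat$.
\end{rem}

\end{document}
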